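# Random maps of sublinear genus and Brownian surfaces of large genus converge to the hyperbolic Brownian plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a uniform triangulation or bipartite quadrangulation of size $n$ and genus $g$, where $g\to\infty$ and $g=o(n)$. We couple its balls of radius of order $(n/g)^{1/4}$ with those of a near-critical infinite hyperbolic map, so that they coincide with probability tending to one. It follows that the scaling limit at this scale is the hyperbolic Brownian plane, and that at all smaller diverging scales it is the Brownian plane. We deduce that Brownian surfaces converge locally to the hyperbolic Brownian plane as their genus tends to infinity.

## 1. Introduction

We treat two models of rooted maps on the orientable surface of genus $g$.

- Model △: triangulations with $2n$ faces, with loops and multiple edges allowed. Put $\lambda_c=1/(12\sqrt3)$ and $\gamma=3$.
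- Model □: bipartite quadrangulations with $n$ faces. Put $\lambda_c=1/12$ and $\gamma=9/8$.

In both models there are $n+2-2g$ vertices. Let $\tau(n,g)$ be the number of such maps, and let $M_{n,g}$ be a uniform one.

For a map $M$, let $B_r(M)$ be the rooted submap induced by the vertices within distance $r$ of the root. Let $M[\rho]$ be the metric graph of $M$ with edges of length $1/\rho$, pointed at the root vertex, with mass $1/(\gamma\rho^4)$ on each vertex. Convergence of such spaces is in law, for the local Gromov–Hausdorff–Prokhorov (GHP) topology.

### Previous results

For $0<\lambda\le\lambda_c$, let $\mathbb M_\lambda$ be the infinite Markovian planar triangulation [C16, Bz18] or quadrangulation [BzT, BL22] with parameter $\lambda$. Its law is recalled in Section 3. At $\lambda_c$ it is the uniform infinite planar triangulation or quadrangulation. As $\rho\to\infty$, $\mathbb M_{\lambda_c}[\rho]$ converges to the Brownian plane $\mathcal P$ of Curien and Le Gall [CL14, W17, Bz18].

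Budzinski [Bz18] constructed the *hyperbolic Brownian plane* $\mathcal H$, a random surface with exponential volume growth. Let $\mathcal V_r$ and $\mathcal Z_r$ be the volume and perimeter of the hull of radius $r$ of $\mathcal P$, and put
$$\Delta_r=e^{-2\mathcal V_r}\int_0^1e^{\mathcal Z_r(1-3t^2)}\,dt .$$
Then $\mathbb E\Delta_r=1$, and the hull of radius $r$ of $\mathcal H$ has the law of that of $\mathcal P$ biased by $\Delta_{2r}$. He obtained $\mathcal H$ as a near-critical scaling limit of the infinite triangulations $\mathbb M_\lambda$.

For finite maps of positive genus, two regimes are understood.

- **Fixed genus.** Bettinelli and Miermont [BM] proved that in model □, with distances multiplied by $(9/8n)^{1/4}$ and vertex masses $1/n$, the map $M_{n,g}$ converges in the GHP sense to the unit-area Brownian surface $(\mathsf S_g,d_g,\mathrm{vol}_g)$.
- **Fixed radius.** Budzinski and Louf [BL21, BL22] proved that if $g/n\to\theta<1/2$, then balls of fixed radius in $M_{n,g}$ converge to those of $\mathbb M_{\lambda(\theta)}$, and $\tau(n-1,g)/\tau(n,g)\to\lambda(\theta)$. Since $\lambda(0)=\lambda_c$, these results do not see the genus when $g=o(n)$.

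Later work on distances and boundaries [BCL, HG1, HG2] is aimed at genus proportional to $n$. For Weil–Petersson surfaces, [WL+] gives fixed-radius limits at positive cusp density and a Brownian plane limit at the planar endpoint.

To my knowledge, no scaling limit of $M_{n,g}$ was known with $g\to\infty$. Nor was the local limit of $\mathsf S_g$ known; its large-genus behaviour is described as poorly understood in [BL21, BL22]. The work [Bz18] makes $\mathcal H$ the natural candidate for both limits. We prove that it is.

### New results

Throughout, set
$$\ell=\frac{2n}{5g},\qquad \lambda_n=\lambda_ce^{-1/\ell},\qquad \rho_n=\Big(\frac{2\ell}{\gamma}\Big)^{1/4}.$$

**Theorem 1.** In either model, let $g\to\infty$ and $g/n\to0$. For every $R>0$,
$$d_{TV}\big(B_{R\rho_n}(M_{n,g}),\,B_{R\rho_n}(\mathbb M_{\lambda_n})\big)\to0 .$$
If $r_n=o(\rho_n)$, then also $d_{TV}\big(B_{r_n}(M_{n,g}),B_{r_n}(\mathbb M_{\lambda_c})\big)\to0$.

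**Theorem 2.** Under the same assumptions, $M_{n,g}[\rho_n]\to\mathcal H$. If $r_n\to\infty$ and $r_n=o(\rho_n)$, then $M_{n,g}[r_n]\to\mathcal P$.

**Theorem 3.** Let $o_g$ be sampled from $\mathrm{vol}_g$. As $g\to\infty$,
$$\Big(\mathsf S_g,\ (5g/4)^{1/4}d_g,\ (5g/4)\,\mathrm{vol}_g,\ o_g\Big)\to\mathcal H .$$

Along the way we prove, in the whole range $1\ll g\ll n$, that
$$\frac{\tau(n-1,g)}{\tau(n,g)}=\lambda_c\Big(1-\frac{5g}{2n}(1+o(1))\Big).\tag{1}$$

### Method

We use the key idea of [CL14]. One compares the likelihood of a large explored region in a finite map and in an infinite map. This couples balls of growing radius, and a scaling limit passes through the coupling.

In [CL14] the likelihood ratio is given by Catalan numbers. No such formula is available here. We first prove (1) by applying a derivation to the Goulden–Jackson and Carrell–Chapuy recurrences. We then recover the counts of maps with a long boundary by deconvolution, using Wiener's Tauberian theorem. The use of these recurrences to exclude handles near the root is inspired by [BL21].

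Below, $c$ and $C$ are positive constants that do not depend on $n$ or $g$ and may change from line to line.

## 2. Ratio estimates

Sequences are indexed by $\mathbb Z$. We write $*$ for convolution and $\nabla a(n)=a(n)-a(n-1)$. Put
$$t_g(n)=\lambda_c^n\tau(n,g),\qquad x_g(n)=t_g(n)/\beta(n),$$
where $\beta$ is given in the table below. For $g\ge1$ these sequences vanish when $n<2g-1$.

Separating the planar terms in the recurrences of Goulden–Jackson [GJ08] (as stated in [BL21, §1.2]) and Carrell–Chapuy [CC15] gives, for $g,n\ge1$,
$$(1+\beta)x_g=\mu*x_g+y_g,\tag{2}$$
$$y_g(n)=q(n)\,x_{g-1}(n-2)+q_0\sum_{i=1}^{g-1}(x_i*x_{g-i})(n-2).\tag{3}$$

| | △ | □ |
|---|---|---|
| $\beta(n)$ | $1/(3n+2)$ | $1/(2n+1)$ |
| $q(n)$ | $n(3n-2)/36$ | $(2n-1)(2n-2)/144$ |
| $q_0$ | $1/36$ | $1/24$ |
| $x_0(-1),\ x_0(0)$ | $1/(2\lambda_c),\ 2$ | $0,\ 1$ |
| $\mu(k),\ k\ge1$ | $x_0(k-2)/18$ | $\frac23\mathbf 1_{k=1}+x_0(k-2)/12$ |
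| $\tau(n,0)$ | $\frac{2\cdot4^n(3n)!!}{(n+2)!\,n!!}$ | $\frac{2\cdot3^n(2n)!}{n!\,(n+2)!}$ |

Stirling's formula gives $\mu(k)=ck^{-3/2}(1+O(1/k))$.

The sequence $\mu$ is a probability distribution. Indeed, the genus-zero recurrence reads $(1+\beta(n))x_0(n)=q_0(x_0*x_0)(n-2)$, with an extra term $\frac23x_0(n-1)$ on the right in model □. Divide by $x_0(n)$ and let $n\to\infty$, using $x_0*x_0\sim2(\sum x_0)\,x_0$. This gives $\sum\mu=1$.

Up to a constant factor, $y_1(n)$ equals
$$\frac{\Gamma(\frac n2+\frac13)\Gamma(\frac n2+\frac23)}{\Gamma(\frac n2)\Gamma(\frac n2+\frac12)}\ \text{ in △},\qquad \Big(1-\frac1n\Big)\frac{\Gamma(n+\frac12)}{\Gamma(n)}\ \text{ in □}.$$
So $y_1$ is strictly increasing for $n\ge1$, and for some real $c'$,
$$y_1(n)=c\sqrt n\,\big(1+c'/n+O(n^{-2})\big).\tag{4}$$

For $y$ supported on $n\ge1$, let $Gy$ be the solution $x$ of $(1+\beta)x=\mu*x+y$ supported on $n\geq1$. If $y\ge0$, then $0\le Gy\le u*y$, where $u=\sum_{j\ge0}\mu^{*j}$ is the renewal sequence.

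By the renewal theorem, $u(k)\to0$. A renewal in an interval of length $l\ge1$ is the last one in that interval with probability at least $\mu((l,\infty))$. Hence the sum of $u$ over such an interval is at most $C\sqrt l$. Restrict $\beta$ to $n\geq 1$ and split it into dyadic blocks. Dominated convergence then gives $(u*\beta)(n)\to0$.

Applying $\nabla$ to (2) gives
$$(1+\beta(n))\nabla x_g(n)=(\mu*\nabla x_g)(n)+\nabla y_g(n)+|\nabla\beta(n)|\,x_g(n-1).$$
By induction on $g$, all the $x_g$ and $y_g$ with $g\ge1$ are therefore nondecreasing, and
$$G\nabla y_g\le\nabla x_g,\qquad \nabla x_g(n-1)\le \frac{2}{\mu(1)}\nabla x_g(n).\tag{5}$$

Define
$$\mathcal Da(n)=na(n)-(n-1)a(n-1)=(n-1)\nabla a(n)+a(n).$$
This operator is a derivation for convolution: $\mathcal D(a*b)=\mathcal Da*b+a*\mathcal Db$. For a pointwise product, and for the shift $Ja(n)=a(n-2)$, we have
$$\mathcal D(fa)(n)=f(n)\mathcal Da(n)+(n-1)\nabla f(n)\,a(n-1),\qquad \mathcal DJa=J\mathcal Da+2\nabla Ja.\tag{6}$$

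**Proposition 4.** Let $\alpha_g=(5g-1)/2$. For every $\varepsilon>0$ there is $K$ such that, for all $g\ge1$, pointwise,
$$|\mathcal Dx_g-\alpha_gx_g|\le(2g-1)(\varepsilon x_g+K\nabla x_g).$$

*Proof.* Write $Ha=\varepsilon a+K\nabla a$, with $K$ to be chosen. In this proof $C$ does not depend on $\varepsilon$ or $K$. We argue by induction on $g$.

*Step 1.* We show that $E':=\mathcal Dy_g-(\alpha_g-\frac12)y_g$ satisfies
$$|E'|\le(2g-2)Hy_g+C\nabla y_g.\tag{7}$$
For $g=1$, (4) gives $E'(n)=O(n^{-1/2})$, while $\nabla y_1(n)\ge cn^{-1/2}$ on the support of $y_1$. This proves (7).

For $g\ge2$ we check (7) for each summand $b$ of (3). Note that
$$\alpha_g-\tfrac12=\alpha_i+\alpha_{g-i}=\alpha_{g-1}+2 .$$
For $b=J(x_i*x_{g-i})$, the derivation rule, (6) and the induction hypothesis bound the error by $(2g-2)Hb+2\nabla b$.

For $b=qa$ with $a=Jx_{g-1}$, we have $\nabla b(n)=q(n)\nabla a(n)+\nabla q(n)a(n-1)$, and both terms are nonnegative. By (6),
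$$\mathcal Db(n)-q(n)\mathcal Da(n)-2b(n)=\big[(n-1)\nabla q(n)-2q(n)\big]a(n-1)-2q(n)\nabla a(n).$$
Since $q$ is quadratic, the bracket is $O(\nabla q(n))$. So the right side is at most $C\nabla b(n)$ in absolute value. Also
$$q\,|\mathcal Da-\alpha_{g-1}a|\le(2g-3)Hb+2\nabla b .$$
This proves (7).

*Step 2.* Write $x=x_g$ and $E=\mathcal Dx-\alpha_gx$. Put
$$\zeta(k)=k\mu(k)-\tfrac12\mu((k,\infty))\quad (k\ge0),\qquad \zeta(k)=0\quad(k<0).$$
The leading terms cancel, so $\zeta(k)=O(k^{-3/2})$. Moreover $\nabla\zeta=\mathcal D\mu+\frac12\mu-\frac12\mathbf 1_{\{0\}}$.

Apply $\mathcal D-\alpha_g$ to (2), and substitute $y_g=(1+\beta)x-\mu*x$ in the leftover term $-\frac12y_g$. This gives
$$(1+\beta)E=\mu*E+E'+\zeta*\nabla x+R,$$
where $R(n)=(n-1)|\nabla\beta(n)|\,x(n-1)-\frac12\beta(n)x(n)$. Since $(n-1)|\nabla\beta(n)|\le\beta(n)$, we have $|R|\le\beta x$. By (5), (7) and monotonicity,
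$$|E|\le(2g-2)Hx+C\nabla x+(u*|\zeta|)*\nabla x+(u*\beta)\,x .$$

The sequences $u*|\zeta|$ and $u*\beta$ are bounded and tend to $0$. Choose $k_0$ beyond which both are at most $\varepsilon/2$. Since $x(n)=\sum_{k\ge0}\nabla x(n-k)$, the last two terms total at most
$$\varepsilon x(n)+C\sum_{k=0}^{k_0}\nabla x(n-k)\le\varepsilon x(n)+K_0\nabla x(n).$$
The last inequality uses (5), and $K_0$ depends only on $\varepsilon$. Taking $K=C+K_0$ closes the induction. ∎

Since $\varepsilon$ is arbitrary, Proposition 4 gives $\nabla x_g(n)/x_g(n)\sim5g/(2n)$ whenever $1\ll g\ll n$. As $\beta(n-1)/\beta(n)=1+O(1/n)$, this proves (1). Multiplying these ratios, we obtain for every fixed $K$
$$t_g(n+k)=(1+o(1))\,e^{k/\ell}\,t_g(n)\quad\text{uniformly for }|k|\le K\ell.\tag{8}$$

We also need to bound
$$e_g=x_{g-1}+\sum_{i=1}^{g-1}t_i*t_{g-i}.$$

**Lemma 5.**
(a) For $g\ge2$ and $m\le n$, we have $t_g(m)\le Ct_g(n)$.
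(b) For $g$ large, $n\ge4g$ and $m\le n-2$, we have $e_g(m)\le Cg\,n^{-3/2}t_g(n)$.

*Proof.* Take $\varepsilon=1/2$ in Proposition 4, with $K\geq1$ an integer.

(a) We get $(n+2gK)\nabla x_g(n)\ge2x_g(n)$. For $n\ge2gK$ this gives $x_g(n-1)\le(1-1/n)x_g(n)$, and hence $t_g(n-1)\le t_g(n)$. On $[g,2gK]$, the sequence $x_g$ is nondecreasing and $\beta$ varies by a bounded factor. Below $g$, the sequence $t_g$ vanishes. This proves (a).

(b) Proposition 4 also gives $\nabla x_g(n)\le C(g/n)x_g(n)$ for all $g,n\ge1$; the bound is trivial when $n\le4gK$. Hence
$$x_g(n)-x_g(n-k)\le\min(1,Cgk/n)\,x_g(n).$$
Averaging over $k$ with law $\mu$ and using (2), we get
$$y_g(n)\le C\sqrt{g/n}\;x_g(n).\tag{9}$$
In particular $x_{g-1}(n-2)\le Cg^{1/2}n^{-5/2}x_g(n)$ for $g\geq 2$. Iterating, for $1\le i<g\le n/4$,
$$x_{g-i}(n-2i)\le\big(Cg^{1/2}n^{-5/2}\big)^i\,x_g(n).\tag{10}$$

Next, $x_i(m)\le(u*y_i)(m)\le C\sqrt m\,y_i(m)$. By (3) and induction, $x_i(m)\le k_i\,m^{(5i-3)/2}$, where $k_1=C$ and $k_i=C(k_{i-1}+\sum_{j=1}^{i-1}k_jk_{i-j})$. This Catalan-type recursion grows at most exponentially. Thus
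$$t_i(m)\le C^im^{5(i-1)/2}.\tag{11}$$

In each convolution in $e_g$, one of the two genera is at least $2$. By (a) and monotonicity of $x_{g-1}$, it therefore suffices to treat $m=n-2$. The term $x_{g-1}(n-2)$ is covered by (10).

Put $L=n/\sqrt g$, and consider the products $t_i(m_1)t_{g-i}(m_2)$ with $m_1+m_2=n-2$. By (3) and (9), those with $m_1,m_2\ge L$ total at most
$$\frac{C\,y_g(n)}{Ln}\le Cg\,n^{-3/2}t_g(n).$$
If $m_1<L$ and the product is nonzero, then $m_1\ge2i-1$, so $n/2\le m_2\le n-2i$. By (10) and (11), these products total at most
$$CL^{-3/2}\,t_g(n)\sum_{i\ge1}\big(Cg^{1/2}(L/n)^{5/2}\big)^i\le Cn^{-3/2}t_g(n),$$
because $g^{1/2}(L/n)^{5/2}=g^{-3/4}$. The case $m_2<L$ is symmetric. ∎

## 3. Peeling and first-passage volumes

We use Angel's peeling [A03] in model △ and Budd's lazy peeling [Bd16] in model □.

In model △, a boundary of *perimeter* $p$ is a rooted simple boundary of length $p$. Different boundaries are vertex-disjoint. The *size* of a map is its number of inner vertices.

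In model □, a boundary of perimeter $p$ is a rooted face of degree $2p$, not necessarily simple. The size is the number of inner faces.

A *disc* is a finite planar map with one boundary. This includes the single edge in △ and the single vertex in □.

Open the root edge of a closed map into a 2-gon, and in model △ insert a loop in it at the root vertex. This standard transformation preserves distances. It identifies the maps counted by $\tau(n,g)$ with the genus-$g$ maps of perimeter $1$ and size $n-s_g$, where $s_g=2g-1$ in △ and $s_g=0$ in □.

Peeling an edge of a map with one boundary, of perimeter $p$, has one of two outcomes.

1. A triangle with an inner apex (△) or a quadrangle (□) is removed. The perimeter increases by one and the size decreases by one.
2. The boundary splits into two boundaries, with $p_1+p_2=p+1$ in △ and $p_1+p_2=p-1$ in □. The total size is unchanged.

If a split cuts off a disc, we add the disc to the explored region and continue in the other part. We never explore discs, so this is unambiguous. Any other split is called *bad* and stops the exploration. In a bad split, $1\le p_1,p_2\le p$.

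Fix a deterministic rule for choosing the next edge. A *history* $\mathfrak h$ is the record of finitely many steps that are not bad, including the discs removed. It determines the explored region, which is a planar map with a hole of perimeter $p(\mathfrak h)$. It also determines the total size $v(\mathfrak h)$ removed. The maps whose exploration starts with $\mathfrak h$ are in bijection with the possible fillings of the hole.

In $\mathbb M_\lambda$ there are no bad steps, and
$$\mathbb P_\lambda(\mathfrak h)=c_{p(\mathfrak h)}(\lambda)\,\lambda^{v(\mathfrak h)}.\tag{12}$$
The constants are given in [Bz18, §1.2] and [BL22]. With $\lambda=\lambda_cz$ they read
$$c_p(\lambda)=\Big(\frac b{\psi(z)}\Big)^{p-1}S_p(\chi(z)),\qquad S_p(y)=\sum_{j=0}^{p-1}\binom{2j}j\Big(\frac y4\Big)^j,$$
where
$$\text{△:}\quad b=12,\quad \psi=\frac z{\sqrt{3-2\psi}},\quad\chi=\frac\psi{3-2\psi};$$
$$\text{□:}\quad b=8,\quad\psi=\frac{2z}{2+\sqrt{1-z}},\quad\chi=\frac{2-2\sqrt{1-z}}{2+\sqrt{1-z}}.$$
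(Our $\chi$ is $4h$ in [Bz18] and $1/\omega$ in [BL22].)

Both $\psi$ and $\chi$ are generating functions of probability laws that charge every positive integer. As $z\to1$ in the closed unit disc,
$$1-\psi\sim\kappa\sqrt{1-z},\qquad1-\chi\sim3\kappa\sqrt{1-z},\tag{13}$$
with $\kappa=\sqrt{2/3}$ in △ and $\kappa=1/2$ in □. Write $c_p=c_p(\lambda_c)$, so that $c_p\asymp b^p\sqrt p$.

Let $(\Pi_k,V_k)$ be the perimeter and the size removed after $k$ steps. Unless stated otherwise, $\mathbb P$ and $\mathbb E$ refer to $\lambda=\lambda_c$. Under $\mathbb P$, the chain $\Pi$ is the Doob transform, by $p\mapsto S_p(1)$, of a random walk killed on leaving $\{1,2,\dots\}$. The steps of this walk are at most $1$, and equal $1$ with probability $b\lambda_c$. We claim that
$$\mathbb E\,\#\{k:\Pi_k=p\}\le C\sqrt p.\tag{14}$$
By time reversal, the expected number of visits of the killed walk to $p$ equals the expected number of times at which the free walk, started at $1$, is at its running maximum and that maximum is $p$. This is at most $1/(b\lambda_c)$. Multiplying by $S_p(1)\le 2\sqrt p$ gives (14).

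Let $\sigma_p$ be the hitting time of $p$. It is finite under every $\mathbb P_\lambda$, because up-steps have size one and positive probability from every state. Put
$$W_p=V_{\sigma_p},\qquad W_{p,N}=W_N-W_p\quad(p\le N).$$
By the Markov property, $W_p$ and $W_{p,N}$ are independent. Summing (12) over the histories stopped at $\sigma_p$ gives, for $0<z\le1$,
$$\mathbb E\,z^{W_p}=\frac{c_p}{c_p(\lambda_cz)}=\psi(z)^{p-1}\frac{S_p(1)}{S_p(\chi(z))}.\tag{15}$$

Define the entire function
$$\Phi(x)=\int_0^1e^{\kappa x(1-3t^2)}\,dt .$$

**Lemma 6.** Let $\ell\to\infty$, $p/\sqrt\ell\to x'\ge0$ and $N/\sqrt\ell\to x>x'$.

(a) For $s>0$, $\mathbb Ee^{-sW_p/\ell}\to1/\Phi(x'\sqrt s)$. The variable $W_N/\ell$ converges in law to a variable $W>0$, and $\mathbb Ee^{-sW}\ne0$ whenever $\operatorname{Re}s>0$.

(b) There is a continuous probability density $f$, with $\int e^{-w}f(w)\,dw=\Phi(x')/\Phi(x)$, such that
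$$\sup_{k\in\mathbb Z}\big|\ell\,\mathbb P(W_{p,N}=k)-f(k/\ell)\big|\to0 .$$

*Proof.* (a) The limit follows from (13), (15) and $4^{-j}\binom{2j}j\sim(\pi j)^{-1/2}$. Since $\Phi(0)=1$ and $\Phi(+\infty)=\infty$, the continuity theorem gives a limit $W\in(0,\infty)$. The identity $\Phi(x\sqrt s)\,\mathbb Ee^{-sW}=1$ extends analytically to $\operatorname{Re}s>0$. So the transform has no zero there.

(b) By independence, $W_{p,N}/\ell$ converges in law, with limiting Laplace transform $\Phi(x'\sqrt s)/\Phi(x\sqrt s)$. By (15) and analytic continuation, for $|z|\le1$,
$$\frac{S_N(\chi(z))}{S_N(1)}\;\mathbb Ez^{W_{p,N}}=\psi(z)^{N-p}\,\frac{S_p(\chi(z))}{S_p(1)}.$$
The last fraction has modulus at most $1$.

For $|y|\le1$ and $y\ne1$, Abel summation gives
$$|S_N(y)-(1-y)^{-1/2}|\le\frac{2}{\sqrt N\,|1-y|}.$$
So if $N|1-y|\ge16$, then $S_N(1)/|S_N(y)|\le4\sqrt{N|1-y|}$.

By (13) and aperiodicity, for $|\theta|\le\pi$ we have $|\psi(e^{i\theta})|\le e^{-c|\theta|^{1/2}}$ and $|1-\chi(e^{i\theta})|\asymp|\theta|^{1/2}$. Therefore
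$$\big|\mathbb Ee^{i\xi W_{p,N}/\ell}\big|\le C|\xi|^{1/4}e^{-c|\xi|^{1/2}}\qquad\text{for }C\le|\xi|\le\pi\ell .$$
Fourier inversion and dominated convergence give the claim. ∎

## 4. Comparison of likelihoods

In this section $1\ll g\ll n$. Let $\mathbb P_{n,g}(\mathfrak h)$ be the probability that the exploration of $M_{n,g}$ starts with $\mathfrak h$.

**Proposition 7.** For every $K>0$, uniformly over histories with $p(\mathfrak h)\le K\sqrt\ell$ and $v(\mathfrak h)\le K\ell$,
$$\mathbb P_{n,g}(\mathfrak h)\ge(1-o(1))\,\mathbb P_{\lambda_n}(\mathfrak h).$$

*Proof.* Put $x=2K$ and $N=\lfloor x\sqrt\ell\rfloor$. Constants may now depend on $K$.

Let $a_p(m)$ count the genus-$g$ maps of perimeter $p$ and size $m-s_g$. Let $d_{p,p'}(m)$ count the objects of total size $m-s_g$, with two ordered boundaries of perimeters $p$ and $p'$, that are of one of two types:

- a connected map of genus $g-1$;
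- a pair of maps with one boundary each, whose genera are positive and sum to $g$.

Normalise by setting
$$A_p(m)=\frac{\lambda_c^ma_p(m)}{c_p},\qquad D_{p,p'}(m)=\frac{\lambda_c^md_{p,p'}(m)}{c_pc_{p'}}.$$
Then $A_1=t_g$. For a history with perimeter $p$ and removed size $v$,
$$\mathbb P_{n,g}(\mathfrak h)=c_p\lambda_c^v\,\frac{A_p(n-v)}{t_g(n)}.\tag{16}$$

*Step 1: three counting inequalities.* Among the maps of perimeter $p$, count only those whose exploration reaches perimeter $p'\ge p$ without a bad step. By (12),
$$A_p(m)\ge\mathbb E\,A_{p'}(m-W_{p,p'}).\tag{17}$$

Similarly, take an object counted by $d_{p,p'}$. Glue a history stopped at $\sigma_p$ to its first boundary, and a history stopped at $\sigma_{p'}$ to its second. The result is counted by $d_{1,1}$. This operation is injective: no component of the original object is a disc, so exploring from each boundary in turn recovers the two histories. With $W'$ an independent copy of the process $(W_p)$,
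$$D_{1,1}(m)\ge\mathbb E\,D_{p,p'}(m-W_p-W'_{p'}).\tag{18}$$

Finally, the exploration of a finite genus-$g$ map either reaches perimeter $N$ or makes a bad step first. A bad step leaves an object counted by some $d_{p_1,p_2}$. So the difference
$$\mathrm{Err}(m):=t_g(m)-\mathbb EA_N(m-W_N)$$
satisfies
$$0\le\mathrm{Err}(m)\le\mathbb E\sum_{k<\sigma_N}\ \sum_{(p_1,p_2)}\frac{c_{p_1}c_{p_2}}{c_{\Pi_k}}\,D_{p_1,p_2}(m-V_k).\tag{19}$$
The inner sum is over the at most $\Pi_k$ splits of $\Pi_k$ with $p_1,p_2\geq1$.

*Step 2: bad steps are negligible on average.* Undoing the root transformation at two boundaries of perimeter $1$ gives either a pair of rooted maps, or a rooted map with a second marked edge. The multiplicity is bounded; see [BL21, §1.2] for △, while in □ one just closes the two 2-gons. Hence $D_{1,1}(m)\le Ce_g(m-1)$ in △, and $D_{1,1}(m)\le Ce_g(m)$ in □.

Since $gn^{-3/2}\asymp g^{-1/2}\ell^{-3/2}$, Lemma 5(b) and (8) give, for each fixed $R$,
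$$\sup_{m\le n+R\ell}D_{1,1}(m)\le C_R\,g^{-1/2}\ell^{-3/2}\,t_g(n).\tag{20}$$

By Lemma 6, choose $w$ such that $\mathbb P(W_N\le w\ell)\ge1/2$ for large $n$. The same then holds for $W_p$ with $p\le N$. For an interval $I$, put $I^+=I+[0,2w\ell]$. Summing (17), started from perimeter $1$, and (18) over $I^+$ gives, for $p,p'\le N$,
$$\sum_{I}A_p\le2\sum_{I^+}t_g,\qquad\sum_ID_{p,p'}\le4\sum_{I^+}D_{1,1}.\tag{21}$$

Now sum (19) over $|m-n|\le R\ell$. The shift by $V_k$ only moves this window to the left, so (21) and (20) apply to it. For a split of $p$ we have $c_{p_1}c_{p_2}/c_p\le C\sqrt p$. With (14), we obtain
$$\sum_{|m-n|\le R\ell}\mathrm{Err}(m)\le C_R\Big(\sum_{p<N}\sqrt p\cdot p\cdot\sqrt p\Big)\,\ell\cdot g^{-1/2}\ell^{-3/2}t_g(n)\le C_R\,g^{-1/2}\,\ell\,t_g(n).\tag{22}$$

*Step 3: deconvolution.* Consider the measures on $\mathbb R$
$$\eta_n=\frac1{\ell\,t_g(n)}\sum_{k\in\mathbb Z}A_N(n+k)\,\delta_{k/\ell}.$$
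We claim that
$$\eta_n\to\Phi(x)\,e^a\,da\quad\text{vaguely}.\tag{23}$$

By (21) and (8), $\limsup_n\eta_n([a,a+1])\le Ce^a$ for each $a$. By (21), (8) and Lemma 5(a), for each $R$ the quantity $\sup_{a\le R}\eta_n([a,a+1])$ is bounded in $n$. Let $\eta$ be a subsequential vague limit.

Let $\varphi$ be continuous with compact support. By (8) and (22),
$$\mathbb E\int\varphi(a+W_N/\ell)\,\eta_n(da)\to\int\varphi(a)e^a\,da .$$
The functions $s\mapsto\int\varphi(a+s)\,\eta_n(da)$ are uniformly bounded on $s\ge0$, and they converge locally uniformly along the subsequence. So the left side tends to $\mathbb E\int\varphi(a+W)\,\eta(da)$.

Put $\tilde\eta(da)=e^{-a}\eta(da)$ and $\pi(ds)=e^{-s}\,\mathbb P(W\in ds)$. We have shown that $\tilde\eta*\pi$ is Lebesgue measure. The measure $\tilde\eta$ gives uniformly bounded mass to unit intervals, and $\pi$ has total mass $1/\Phi(x)$. Hence
$$F=\varphi*\tilde\eta-\Phi(x)\int\varphi$$
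is bounded and continuous, and $F*\pi=0$.

Wiener's theorem states that if $k\in L^1(\mathbb R)$ has a nowhere vanishing Fourier transform, $F$ is bounded and $F*k=0$, then $F=0$ almost everywhere. Apply it with $k$ the convolution of $\pi$ and a Gaussian density. The hypothesis holds by Lemma 6(a). Thus $F=0$ for every $\varphi$, which proves (23).

*Step 4: a pointwise bound.* By compactness, it suffices to treat sequences of histories with $p/\sqrt\ell\to x'\le K$ and $v/\ell\to v'\le K$. By (17),
$$\frac{A_p(n-v)}{t_g(n)}\ge\int\ell\,\mathbb P(W_{p,N}=-v-a\ell)\,\eta_n(da).$$
Restrict the integral to a compact interval, apply Lemma 6(b) and (23), and then let the interval grow. This gives
$$\liminf\frac{A_p(n-v)}{t_g(n)}\ge\Phi(x)\int f(-v'-a)\,e^a\,da=\Phi(x')\,e^{-v'}.$$
On the other hand, by (12), (15) and Lemma 6(a),
$$\frac{\mathbb P_{\lambda_n}(\mathfrak h)}{c_p\lambda_c^v}\to\Phi(x')\,e^{-v'}.\tag{24}$$
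Comparing with (16) finishes the proof. ∎

## 5. The near-critical infinite maps

Let $B_r^\bullet$ denote the hull of radius $r$. It consists of the faces incident to a vertex at distance less than $r$ from the root, together with the finite components of their complement. Write $|\cdot|$ for the number of vertices.

**Proposition 8.** In both models, $\mathbb M_{\lambda_n}[\rho_n]\to\mathcal H$ as $\ell\to\infty$. Moreover $|B^\bullet_{\lfloor r\rho_n\rfloor}(\mathbb M_{\lambda_n})|/\ell$ is tight for each $r>0$.

For triangulations this is [Bz18, Theorem 1] and its proof. We follow that proof in a form that also covers quadrangulations.

*Proof.* We use three known facts, valid in both models.

**(i)** The convergence $\mathbb M_{\lambda_c}[\rho]\to\mathcal P$ holds jointly with the convergence of $|B^\bullet_{\lfloor r\rho\rfloor}|/(\gamma\rho^4)$ to $\mathcal V_r$ at any finitely many radii.

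For △ this is [Bz18, Theorem 2]. For □, the local GHP convergence is in [CL14, W17]. By [Bz18, §2.1], if one-ended length spaces converge in this topology to a one-ended length space whose measure has full support, then their hull volumes converge at every continuity radius. Any fixed radius is almost surely a continuity radius of $\mathcal V$. Finally, the vertex set of the metric hull of integer radius $j$ lies between those of $B^\bullet_{j-2}$ and $B^\bullet_{j+2}$.

**(ii)** By [CL17, Theorems 1 and 2, and Section 6], there are model-dependent constants $\mathsf p,\mathsf v,\mathsf h$ and model-independent processes $(S^+,Z)$ and $(\mathcal L,\mathcal M)$ with the following properties, in the Skorokhod sense.

- In the face-by-face peeling of $\mathbb M_{\lambda_c}$ with simple boundaries, the perimeter and volume after $\lfloor kt\rfloor$ steps, divided by $\mathsf pk^{2/3}$ and $\mathsf vk^{4/3}$, converge to $(S^+_t,Z_t)$. Here $S^+$ is a spectrally negative $3/2$-stable process conditioned to stay positive, and $Z$ jumps only when $S^+$ does.
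- The perimeter and volume of $B^\bullet_{\lfloor r\rho\rfloor}$, divided by $\mathsf p\mathsf h^{-2}\rho^2$ and $\mathsf v\mathsf h^{-4}\rho^4$, converge to $(\mathcal L_r,\mathcal M_r)$.

In model □, perimeter again means half the boundary length.

**(iii)** The process $\mathcal L$ is a measurable function of the process $\mathcal M$ [Bz18, §2.3].

Let $t$ be a planar map with a simple hole of perimeter $p$. By the spatial Markov property (12), the probability that $\mathbb M_\lambda$ consists of $t$ and a filling with simple boundary has the form $\tilde c_p(\lambda)\lambda^{|t|}$. In model □, this uses that $|t|$ and the number of faces of $t$ differ by a function of $p$.

In face-by-face peeling, the perimeter also increases by at most one per step. Let $\tilde W_p$ be the volume when it first reaches $p$. The argument for (15) gives $\tilde c_p(\lambda_c)/\tilde c_p(\lambda_cz)=\mathbb Ez^{\tilde W_p}$. So the law of a hull of $\mathbb M_{\lambda_n}$ has density
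$$\frac{e^{-|t|/\ell}}{\mathbb E\,e^{-\tilde W_p/\ell}}\tag{25}$$
with respect to the law of the same hull of $\mathbb M_{\lambda_c}$.

Let $T$ be the first passage time of $S^+$ at $1$. Almost surely, $(S^+,Z)$ is continuous at $T$, and $S^+$ exceeds $1$ immediately afterwards. So (ii) gives $\tilde W_p/(\mathsf v(p/\mathsf p)^2)\to Z_T$ in law.

Put $\Lambda(s)=\mathbb Ee^{-sZ_T}$ and $a=\mathsf v/(\gamma\mathsf h^4)$. By (i) and (ii), $a\mathcal M$ has the law of $\mathcal V$. In particular, $a$ is the same in both models.

In any joint subsequential limit of the rescaled map and its hull processes, we have $a\mathcal M=\mathcal V$. By (iii), $\mathcal L$ is then a fixed function of $\mathcal P$. Recall that $\gamma\rho_n^4=2\ell$. It follows that, jointly with $\mathbb M_{\lambda_c}[\rho_n]\to\mathcal P$, the density (25) at radius $\lfloor r\rho_n\rfloor$ converges to
$$\frac{e^{-2a\mathcal M_r}}{\Lambda(2a\mathcal L_r^2)}.$$
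This is the same functional of $\mathcal P$ in both models. In model △ it equals $\Delta_r$, by [Bz18].

The densities and their limit all have mean one, so the densities are uniformly integrable. This transfers tightness of the hull volume from $\mathbb M_{\lambda_c}$ to $\mathbb M_{\lambda_n}$. The hull of radius $r\rho_n$ determines the ball of radius $r\rho_n/3$ with its induced metric. So these rescaled balls converge to the ball of $\mathcal P$ biased by $\Delta_r$, which is the ball of $\mathcal H$. ∎

## 6. Proofs of the theorems

**Proof of Theorem 1.** Let $r=\lceil R\rho_n\rceil$. Always peel an edge incident to a boundary vertex that is closest to the root within the explored region. Stop at the first time $\vartheta$ at which all vertices of the hole are at distance greater than $r$. The stopped history determines $B_r$, whatever the filling of the hole.

In an infinite map, every edge peeled before $\vartheta$ is incident to a vertex within distance $r$ of the root. Hence $\vartheta<\infty$, the explored faces lie in $B^\bullet_{r+1}$, and $V_\vartheta\le|B^\bullet_{r+1}|$. By Proposition 8, $V_\vartheta/\ell$ is tight under $\mathbb P_{\lambda_n}$.

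With $N=\lfloor x\sqrt\ell\rfloor$, Markov's inequality, (12) and (15) give
$$\mathbb P_{\lambda_n}(\Pi_\vartheta\ge N,\ V_\vartheta\le K\ell)\le\mathbb P_{\lambda_n}(W_N\le K\ell)\le e^K\,\frac{\mathbb Ee^{-2W_N/\ell}}{\mathbb Ee^{-W_N/\ell}}\to e^K\frac{\Phi(x)}{\Phi(\sqrt2\,x)}.$$
The limit tends to $0$ as $x\to\infty$, since $\log\Phi(x)\sim\kappa x$. So $\Pi_\vartheta/\sqrt\ell$ is tight too.

Distinct stopped histories are disjoint events, both in $M_{n,g}$ and in $\mathbb M_{\lambda_n}$. By Proposition 7, for every $K$,
$$\sum_{\mathfrak h\text{ stopped}}\min\big(\mathbb P_{n,g}(\mathfrak h),\mathbb P_{\lambda_n}(\mathfrak h)\big)\ge(1-o(1))\,\mathbb P_{\lambda_n}\big(\Pi_\vartheta\le K\sqrt\ell,\ V_\vartheta\le K\ell\big).$$
Letting $n\to\infty$ and then $K\to\infty$ shows that the left side tends to $1$. So the two maps can be coupled to have the same stopped history with probability tending to one. This is the first assertion.

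Now take $r=\lceil r_n\rceil=o(\rho_n)$ and work under $\mathbb P_{\lambda_c}$. By fact (i) of Section 5, $V_\vartheta/\ell\to0$ in probability. The limit $W$ in Lemma 6 is positive for every $x>0$, so $\Pi_\vartheta/\sqrt\ell\to0$ in probability as well. By (24), the ratio $\mathbb P_{\lambda_n}(\mathfrak h)/\mathbb P_{\lambda_c}(\mathfrak h)$ at the stopped history tends to $1$ in probability. The two infinite maps can therefore be coupled up to time $\vartheta$ with probability tending to one. Together with the first assertion, this gives the second. ∎

**Proof of Theorem 2.** The submap $B_{2r+2}$ determines the metric ball of radius $r$, with its induced distance and its measure. So the first claim follows from Theorem 1 and Proposition 8. The second follows from Theorem 1 and the convergence $\mathbb M_{\lambda_c}[r_n]\to\mathcal P$. ∎

**Proof of Theorem 3.** Work in model □, first with $g$ fixed. We compare the root with a uniform vertex.

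Colour the vertices black and white. The black diagonals of the faces form a map, and the white diagonals form its dual. Choose a rooted spanning tree of the black map. Its complement in the surface is connected, so we can choose a rooted spanning tree of the dual that does not cross it. Send each vertex other than the two tree roots to the face containing the edge to its parent.

This matches all but $2$ vertices with distinct incident faces, and leaves $2g$ faces unmatched. Given the unrooted map, the root lies in a uniform face. So the root vertex can be coupled with a uniform vertex at distance at most $2$ from it, except with probability $O(g/n)$.

We have
$$\frac1{\rho_n}=\Big(\frac{5g}4\Big)^{1/4}\Big(\frac9{8n}\Big)^{1/4},\qquad\frac1{\gamma\rho_n^4}=\frac{5g}4\cdot\frac1n .$$
GHP convergence persists when the spaces are pointed at a sample from their normalised measures. Hence [BM, Theorem 1.1] shows that, as $n\to\infty$ with $g$ fixed, $M_{n,g}[\rho_n]$ converges to the pointed space $X_g$ on the left side of Theorem 3.

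Metrise convergence in law for the local GHP topology. Choose $n_g\ge g^2$ so large that the laws of $M_{n_g,g}[\rho_{n_g}]$ and $X_g$ are within $1/g$ of each other. Theorem 2 applies along $(n_g,g)$ and gives $X_g\to\mathcal H$. ∎
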